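# The conjugacy theorem for complexes of groups and Haglund's commensurability problem

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $X$ be a simply connected, locally finite polyhedral complex. A *uniform lattice* is a subgroup of $\operatorname{Aut}(X)$ acting properly and cocompactly. Two groups are *commensurable* if they have isomorphic finite-index subgroups. For $H\le\operatorname{Aut}(X)$ put
$$G_H=\{g\in\operatorname{Aut}(X): g\sigma\in H\sigma\text{ for every cell }\sigma\}.$$

Lim and Thomas [LT] show that a covering of developable complexes of groups induces a monomorphism of fundamental groups and an isometry of universal covers. Their Conjugacy Theorem goes in the converse direction. It asserts that if $H$ acts without inversions and $\Gamma\le G_H$ acts freely, then $g\Gamma g^{-1}\le H$ for some $g\in G_H$. For trees this is due to Bass [Ba].

In higher dimensions the statement needs correcting. Let $X$ be the square tiling of the plane and $H=\mathbb Z^2$. The non-abelian group generated by $(x,y)\mapsto(x+1,-y)$ and $(x,y)\mapsto(x,y+1)$ acts freely and lies in $G_H$. (The proof in [LT] defines its map $\phi'$ edge by edge and does not verify the morphism axiom for composable edges.) The real question is whether the conclusion holds for a finite-index subgroup of $\Gamma$.

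### Previous results

- Uniform lattices of a tree are conjugate up to finite index (Leighton [Le], Bass–Kulkarni [BK]). Bridson and Shepherd [BS] extended this to all complexes whose lattices are virtually free.
- For free products of graphically discrete groups, Margolis, Shepherd, Stark and Woodhouse [MSSW] obtain abstract commensurability. Their common covering theorem requires vertex spaces with discrete automorphism groups.
- Products of trees have incommensurable uniform lattices [BM, Wi2]. These complexes are not hyperbolic, and the lattices responsible are not virtually special in the sense of [HW].
- Haglund [Ha, Problem 2.4] asked whether two *special* uniform lattices of a CAT(0) cube complex are always conjugate up to finite index. A positive answer is known as Haglund's conjecture [Wo2]. After work in [Ha, Hu, Wo2], Shepherd [Sh] proved it for right-angled buildings, and he records the general problem as open.

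### New results

We first prove a conjugacy theorem in all dimensions, with no assumption on curvature or on the automorphism group. It extends the virtually free case.

**Theorem A.** *Let $H\le\operatorname{Aut}(X)$ be a uniform lattice that is virtually a free product of polycyclic groups. Let $G$ be $G_H$ or $\operatorname{Aut}(X)$. Suppose $\Gamma\le G$ is cocompact and has a finite-index subgroup acting freely. Then for some $g\in G$, the group $g\Gamma g^{-1}\cap H$ has finite index in both $g\Gamma g^{-1}$ and $H$.*

In particular, two finite polyhedral complexes with isomorphic universal covers have a common finite cover whenever one of their fundamental groups is of this kind.

Next we show that the hypothesis on $H$ cannot be replaced by hyperbolicity and specialness, even in dimension two.

**Theorem B.** *There exist a locally finite Gromov-hyperbolic CAT(0) square complex $X$, a uniform lattice $H$ acting without inversions, and subgroups $\Gamma_r\le G_H$, for $r\in\mathbb Q\cap[0,1]$, such that:*

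1. *each $\Gamma_r$ is one-ended and acts freely and cocompactly, with virtually special quotient;*
2. *$\Gamma_0$ has index two in $H$;*
3. *$\Gamma_r$ and $\Gamma_s$ are not commensurable, even as abstract groups, when $r\ne s$.*

This disproves Haglund's conjecture. It also shows that symmetric spaces are not the only source of incommensurable hyperbolic groups with a common model geometry, a point raised in [MSSW, §1].

Finally, there is no computable criterion for the existence of a common cover.

**Theorem C.** *For pairs of compact special square complexes with one-ended hyperbolic fundamental groups, each of the following properties is undecidable:*

1. *the complexes have a common finite cover;*
2. *the groups are commensurable;*
3. *the universal covers are isomorphic;*
4. *the groups are quasi-isometric;*
5. *the groups have homeomorphic Gromov boundaries.*

*Properties 1 and 2 remain undecidable among pairs with isomorphic universal covers.*

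By contrast, the isomorphism problem for hyperbolic groups is decidable [DG].

Section 2 proves Theorem A and is independent of the rest. It uses one result from a preprint [LB], needed only for free factors that are not virtually nilpotent.

## 2. Proof of Theorem A

We find a point with finite $H$-orbit in the space of covering maps $X\to\Gamma\backslash X$. The use of Haar measure is inspired by [Wo1].

### 2.1. Periodic points

A point is *periodic* if its orbit is finite. The following lemma is a variant of the Kitchens–Schmidt theorem on periodic points of group shifts [KS].

**Lemma 1.** *Let $N$ be polycyclic, $F$ a finite group, and $K\le F^N$ a closed shift-invariant subgroup. Let $N'\le N$ have finite index. Suppose $K\rtimes N'$ acts continuously on a compact Hausdorff space $P$, with $K$ acting simply transitively. Then the $N'$-periodic points are dense in $P$.*

*Proof.* We induct on $|F|$, the case $F=1$ being trivial. We may assume that $K$ maps onto every coordinate.

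Suppose $F$ has a proper non-trivial normal subgroup $F_0$. Put $K_0=K\cap F_0^N$, so that $K/K_0\le(F/F_0)^N$. By induction, periodic points are dense in $K_0\backslash P$. They are also dense in the fibre over each such point, by induction applied to its stabilizer. Since $P\to K_0\backslash P$ is open, they are dense in $P$.

Suppose $F=\mathbb Z/p$. Let $M$ be the space of continuous affine functions $P\to\mathbb F_p$. Modulo constants, $M$ is the dual of $K$, which is a quotient of $\mathbb F_p[N]$. So $M$ is a finitely generated $\mathbb F_p[N']$-module. By Pontryagin duality, evaluation identifies $P$ with the linear forms $\lambda$ on $M$ satisfying $\lambda(1)=1$, with the topology of pointwise convergence.

Finitely generated modules over polycyclic groups are residually finite (Jategaonkar [Ja], Roseblade [Ro]). Given $\lambda\in P$ and a finite subspace $D\ni1$ of $M$, choose a finite-index submodule $M'$ with $M'\cap D=0$. Some linear form agrees with $\lambda$ on $D$ and vanishes on $M'$. This form is periodic.

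Suppose finally that $F$ is non-abelian simple. Let $(K_i)_{i\in I}$ be the distinct kernels of the coordinate projections. Goursat's lemma and compactness give $K=\prod_I K/K_i$. Hence $P=\prod_I P_i$, where $P_i=K_i\backslash P$. The group $N'$ acts on $I$, with finitely many orbits, and acts compatibly on $\bigsqcup P_i$.

Let $J\subset I$ be a finite set meeting every orbit, and prescribe $x_j\in P_j$ for $j\in J$. By Mal'cev's theorem, every subgroup of $N'$ is an intersection of finite-index subgroups. So there is a finite-index normal subgroup $N''\le N'$ whose orbits separate the points of the finite set $J\sqcup\bigsqcup_{j\in J}P_j$.

An element of $N''$ fixing $j\in J$ therefore acts trivially on $P_j$. By normality the same holds for every $i\in I$. Extend $J$ to a set of representatives of the $N''$-orbits, choose $x_i\in P_i$ for the new representatives, and translate by $N''$. This gives an $N''$-fixed point with the prescribed coordinates. ∎

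### 2.2. Reductions

Keep $G$ fixed and replace $\Gamma$ and $H$ by finite-index subgroups. We may assume that $\Gamma$ acts freely. Free products of finitely many polycyclic groups are virtually torsion-free. So by Kurosh's theorem we may assume $H=H_1*\dots*H_m$, where each $H_i$ is torsion-free polycyclic and is either infinite cyclic or one-ended.

Choose finite symmetric generating sets $S_i$ of $H_i$, with $S_i=\{t^{\pm1}\}$ when $H_i=\langle t\rangle$. Put $S=\bigcup S_i$.

**Lemma 2.** *Each one-ended factor $H_i$ normalizes a compact open subgroup of $G$.*

*Proof.* A quasi-isometry of $H$ takes each coset of a one-ended factor to within finite Hausdorff distance of a unique such coset [PW, §3]. So $G$ acts on the countable set of these cosets. Let $O$ be the stabilizer of $H_i$.

For a vertex $x$, the group $O$ is the union over $n\in\mathbb N$ of the closed sets $\{g:d_{\rm Haus}(gH_ix,H_ix)\le n\}$. Since $O$ has countable index, it is open by Baire's theorem. Hence $H\cap O=H_i$ is a cocompact lattice in $O$.

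A totally disconnected locally compact group with a polycyclic cocompact lattice has a compact open normal subgroup. This is due to Trofimov [Tr] for virtually nilpotent lattices and to Le Boudec [LB] in general. Apply it to $O$. ∎

Colour the cells of $X$ by their $G$-orbits. Then $G$ is the full group of colour-preserving automorphisms, and $B=\Gamma\backslash X$ inherits a colouring. Let $Z$ be the set of colour-preserving covering maps $X\to B$ that take cells isometrically to cells.

Since $X$ is simply connected, the action $g\cdot z=z\circ g^{-1}$ of $G$ on $Z$ is transitive. It identifies $Z$ with the compact space $G/\Gamma$, which has a $G$-invariant probability measure.

Choose a bounded open set $D\subset X$ such that every closed cell lies in an $H$-translate of $D$. Choose $\rho$ such that $hD\cap D\neq\emptyset$ implies $|h|_S\le\rho$, and put $D^+=\bigcup_{|h|_S\le\rho}hD$. Let $U\le G$ be a compact open subgroup that fixes $D^+$ pointwise and lies in all the subgroups chosen in Lemma 2.

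As $U$ fixes a vertex, it acts freely on $Z$. Its finitely many orbits therefore have equal measure.

### 2.3. Finite models and gluing

**Lemma 3.** *For each $i$ there are a non-empty finite $H_i$-set $\Omega$ and a map $\ell:\Omega\to U\backslash Z$, all of whose fibres have the same size, such that*
$$s\,\ell(\omega)\cap\ell(s\omega)\ne\emptyset\qquad(s\in S_i,\ \omega\in\Omega).\tag{1}$$

*Proof.* Suppose $H_i=\langle t\rangle$. By invariance of the measure, the $t$-translate of a union of $k$ orbits of $U$ meets at least $k$ orbits. Hall's marriage theorem gives a permutation $\tau$ of $\Omega=U\backslash Z$ with $t\omega\cap\tau(\omega)\neq\emptyset$ for all $\omega$. Let $t$ act by $\tau$, and let $\ell$ be the identity.

Suppose $N=H_i$ is one-ended. Let $K\ge U$ be the compact open subgroup it normalizes, and put $O=K\rtimes N$. Then $Z$ is a finite union of compact open orbits $O/\Lambda$. It suffices to treat each orbit separately, since we can then take suitable numbers of copies of the resulting finite sets.

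The discrete group $\Lambda$ is finite-by-polycyclic, so it has a torsion-free subgroup $\Lambda'$ of finite index. Exactly $[\Lambda:\Lambda']$ orbits of $U$ in $O/\Lambda'$ lie over each orbit of $U$ in $O/\Lambda$. We may thus replace $\Lambda$ by $\Lambda'$, so that $K$ acts freely.

Choose an open subgroup $U_1\le U$ that is normal in $K$, and put $K_0=\bigcap_{n\in N}nU_1n^{-1}$. The map $k\mapsto(n^{-1}kn\,U_1)_{n\in N}$ embeds $\bar K=K/K_0$ equivariantly in $(K/U_1)^N$. The space $P=K_0\backslash O/\Lambda$ is a finite union of free $\bar K$-orbits, permuted by $N$.

Apply Lemma 1 to these orbits and to $\bar K$ itself. We obtain a finite-index normal subgroup $N'\le N$ that fixes a point in each orbit, and whose fixed subgroup $\bar K^{N'}$ maps onto $K/U_1$. The group $\bar K^{N'}$ is finite, since it consists of $N'$-invariant functions $N\to K/U_1$.

Let $\Omega$ be the set of $N'$-fixed points in $P$, and let $\ell$ send a point to its $U$-orbit. Condition (1) is immediate. The set $\Omega$ meets each $\bar K$-orbit in one free $\bar K^{N'}$-orbit. It therefore meets each $U$-orbit in exactly $|\bar K^{N'}|/[K:U]$ points. ∎

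*Proof of Theorem A.* By taking disjoint copies, arrange that the sets in Lemma 3 have the same size for all $i$. Identify them by bijections preserving $\ell$. The free product $H$ then acts on one finite set $\Omega$, and (1) holds for all $s\in S$.

All maps in $\ell(\omega)$ have the same restriction $z_\omega$ to $D^+$. By (1), $z_{s\omega}(sx)=z_\omega(x)$ whenever $s\in S$ and $x,sx\in D^+$. Induction on word length gives
$$z_{h\omega}(hx)=z_\omega(x)\qquad(x\in D,\ |h|_S\le\rho).\tag{2}$$

Fix $\omega_0\in\Omega$ and define $f:X\to B$ by
$$f(hx)=z_{h^{-1}\omega_0}(x)\qquad(h\in H,\ x\in D).$$
If $hx=h'x'$, then $|h'^{-1}h|_S\le\rho$, so (2) shows that $f$ is well defined.

On each set $hD$ the map $f$ agrees with an element of $Z$. So it is a colour-preserving local homeomorphism taking cells isometrically to cells. It is invariant under the finite-index subgroup $H'=\operatorname{Stab}_H(\omega_0)$. The induced local homeomorphism $H'\backslash X\to B$ of compact spaces is a covering. Thus $f\in Z$, and
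$$H'\le\operatorname{Stab}_G(f)=g\Gamma g^{-1}$$
for some $g\in G$. Both groups are uniform lattices, so the index is finite. ∎

## 3. Square complexes built from graphs

We attach to a square complex $Y$ a pattern of surfaces indexed by a graph $R$ mapping to $Y$. Different double covers of $R$ will give complexes with the same universal cover. The obstruction to a common finite cover is a holonomy, as in [Ha]. Here, however, it is carried by a subgroup that is not quasiconvex, so specialness does not remove it.

Square complexes may have loops and identified faces. Such a complex is *nonpositively curved* (NPC) if its vertex links have girth at least four. Actions on trees are without inversions.

### 3.1. The base

The following is Wise's form [Wi1] of the Rips construction [Ri]. We include a proof to make its effectiveness clear.

**Lemma 4.** *From a finite presentation of a group $Q$ one can compute a compact NPC square complex $Y$, with $A=\pi_1Y$ hyperbolic, and an epimorphism $\pi:A\to Q$. Its kernel $K$ is non-trivial and is generated by explicit elements $b_1,\dots,b_J$.*

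*Proof.* Let $a_1,\dots,a_m$ be the generators of $Q$, and add letters $b_1,\dots,b_J$. Let $u$ range over the relators of $Q$ and the words $a_i^{\pm1}b_ja_i^{\mp1}$. Define $A$ by the relations $u=w_u$, where $w_u$ is a positive word in the $b_j$ of length $12|u|+16$.

We require that no two-letter subword occurs twice among the $w_u$. This is possible for large $J$: the total length needed is linear in $J$, and there is a de Bruijn word of length $J^2$ without repeated two-letter subwords. Clearly $K=\langle b_1,\dots,b_J\rangle$ is normal, with quotient $Q$.

In the 2-cell bounded by $u$ and $w_u$, draw three chords from each of the $|u|+1$ vertices of $u$. Let them end, without crossings, at positions $4,8,\dots,12|u|+12$ of $w_u$. This cuts the cell into polygons with at least five sides.

In the link of the unique vertex, the corners inside the words $w_u$ form a subdivision of a simple bipartite graph. Every other corner of an original 2-cell gives a path of length four whose interior vertices have degree two. So the link has girth at least four.

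Divide each polygon into squares, one at each corner. The result $Y$ is NPC. Now give each square the metric of one fifth of a regular right-angled hyperbolic pentagon, with the angle $2\pi/5$ at the centre of the polygon. This metric is locally CAT($-1$), so $A$ is hyperbolic. The loop $b_1$ is a locally geodesic path, so $b_1\neq1$. ∎

Call a non-trivial torsion-free group *rigid* if, whenever a finite-index subgroup acts on a tree with cyclic (possibly trivial) edge stabilizers, it fixes a vertex. Rigidity passes to finite-index subgroups. Free groups are not rigid.

**Lemma 5.** *If $Q$ is not virtually cyclic, the group $A$ of Lemma 4 is rigid.*

*Proof.* Suppose a finite-index subgroup $A'$ acts on a tree with cyclic edge stabilizers and no fixed vertex. We may assume the action is minimal. The normal subgroup $K'=K\cap A'$ is infinite and finitely generated. It is not cyclic, because $A'$ is a non-elementary hyperbolic group.

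If $K'$ fixed a vertex, it would fix the whole tree by normality, and so be cyclic. Hence $K'$ has a unique minimal subtree, on which it acts cocompactly. By normality this subtree is the whole tree. Then $A'/K'$ acts on a finite graph with cyclic edge stabilizers. So $Q$ is virtually cyclic, a contradiction. ∎

### 3.2. Attaching surfaces

Let $Y$ be a connected NPC square complex and put $A=\pi_1Y$. Let $R$ be a graph with oriented edges, and let $f:R\to Y$ send vertices to vertices and edges to edges. We do not require $f$ to be an immersion.

For each vertex $v$ of $R$, attach a loop $x_v$ at $f(v)$. Call the result $Y^+$. For an edge $e$ from $v$ to $w$, with image $\epsilon=f(e)$, consider the closed path of length eight
$$c_e=x_v\,\epsilon\,x_w\,\bar\epsilon\,\bar x_v\,\epsilon\,\bar x_w\,\bar\epsilon .$$
Take an annulus made of eight squares. Glue one boundary circle along $c_e$. Glue the other along $pq\bar p\bar q$ in a new rose with two petals $p,q$, each of length two. This attaches a one-holed torus $S_e$ along $c_e$. Doing so for every $e$ gives a square complex $B(Y,R)$.

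Each corner of an attaching path joins two distinct non-adjacent vertices in a link of $Y^+$ or of a rose. The annulus adds a path of length two between them. Hence $B(Y,R)$ is NPC.

The construction commutes with coverings. If $Y'\to Y$ is a covering, then so is
$$B(Y',R\times_YY')\to B(Y,R).$$

Write $\tilde Y$ for the universal cover and $\tilde R=R\times_Y\tilde Y$. Then
$$\Gamma:=\pi_1B(Y,R)=W\rtimes A,\qquad W=\pi_1B(\tilde Y,\tilde R).$$
Collapsing the contractible complex $\tilde Y$ gives
$$W=\big\langle x_v,\ p_e,\ q_e\ \big|\ [x_v,x_w]=[p_e,q_e]\text{ for each edge }e\text{ from }v\text{ to }w\big\rangle.$$
Here the indices run over $\tilde R$, and $A$ permutes the generators through its action on $\tilde R$. Thus $W$ is the free product of the groups $W_L$ generated over the components $L$ of $\tilde R$.

For an edge $e$ of $\tilde R$, the subcomplex $x_v\cup\epsilon\cup x_w\cup S_e$ is locally convex, because its links are full subgraphs. So
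$$\Sigma_e=\langle x_v,x_w,p_e,q_e\rangle$$
is a closed surface group of genus two, and it is quasiconvex.

Call $(Y,R)$ *admissible* if:

- $Y$ is compact and $A$ is hyperbolic and rigid;
- $R$ is finite and non-empty;
- the fundamental group of each component of $R$ has non-trivial image in $A$.

The last condition says that each component $L$ of $\tilde R$ has non-trivial stabilizer $A_L$. From now on all pairs are admissible.

**Lemma 6.** *If a finite-index subgroup $M\le W_L$ acts on a tree with trivial edge stabilizers, it fixes exactly one vertex.*

*Proof.* A non-trivial element fixes at most one vertex. For $g\in W_L$ and an edge $e$ of $L$, the closed surface group $M\cap g\Sigma_eg^{-1}$ is one-ended. So it fixes a unique vertex $t(g,e)$.

If $e$ and $e'$ share a vertex $v$, the two corresponding groups share a non-trivial power of $gx_vg^{-1}$. Since $L$ is connected, $t(g,e)=t(g)$ is independent of $e$. We have $t(gs)=t(g)$ for $s\in\Sigma_e$, and the groups $\Sigma_e$ generate $W_L$. Hence $t$ is constant. Since $m\,t(g)=t(mg)$ for $m\in M$, its value is fixed by $M$. ∎

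**Lemma 7.** *The group $\Gamma$ is torsion-free, hyperbolic and one-ended, and $B(Y,R)$ is virtually special. The subgroup $A$ is malnormal in $\Gamma$. Every rigid subgroup of $\Gamma$ is conjugate into $A$.*

*Proof.* Torsion-freeness follows from nonpositive curvature. We have $\pi_1Y^+=A*F$ with $F$ free. The group $\Gamma$ is obtained from $A*F$ by successively amalgamating the free groups $\pi_1S_e$ along their boundary subgroups. An amalgam of hyperbolic groups over an infinite cyclic subgroup that is malnormal in one factor is hyperbolic [BF, KM]. So $\Gamma$ is hyperbolic. A compact NPC cube complex with hyperbolic fundamental group is virtually special by Agol's theorem [Ag].

Consider the Bass–Serre tree of this cyclic splitting. Its edge stabilizers lie in $W$, so a non-trivial element of $A$ fixes only the vertex stabilized by $A*F$. If $A\cap gAg^{-1}\neq1$, it follows that $g\in A*F$, and hence $g\in A$.

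A rigid subgroup fixes a vertex of this tree and is not free. So it is conjugate into $A*F$. For the same reasons it is then conjugate into $A$.

Finally, let $\Gamma$ act on a tree with trivial edge stabilizers. Then $A$ fixes a unique vertex, and so does each $W_L$. These vertices coincide, since the non-trivial group $A_L$ normalizes $W_L$ and therefore fixes both. Thus $\Gamma$ fixes a vertex. By Stallings' theorem it is one-ended. ∎

## 4. Two invariants

### 4.1. Commensurability

**Proposition 8.** *Let $(Y_1,R_1)$ and $(Y_2,R_2)$ be admissible, with $A_i=\pi_1Y_i$. Suppose the groups $\Gamma_i=\pi_1B(Y_i,R_i)$ are commensurable. Then there are finite-index subgroups $A_i'\le A_i$, an isomorphism $A_1'\to A_2'$, and a bijection $\pi_0(\tilde R_1)\to\pi_0(\tilde R_2)$ that is equivariant for this isomorphism.*

*Proof.* For an admissible pair, let $T$ be the following Bass–Serre tree of the free product $W=*_LW_L$. Its *white* vertices are the elements of $W$. Its *black* vertices are the cosets $wW_L$. Each $w$ is joined to each $wW_L$.

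The group $\Gamma=W\rtimes A$ acts on $T$, with $W$ acting by translation and $A$ by conjugation. The white vertex $1$ has stabilizer $A$, and its neighbours form the $A$-set $\pi_0(\tilde R)$. Edge stabilizers are conjugates of the groups $A_L$, so they are infinite. By malnormality, no non-trivial element fixes two white vertices.

Let $\Delta$ be a group embedded with finite index in both $\Gamma_1$ and $\Gamma_2$. It acts on both trees $T_1$ and $T_2$. We construct a $\Delta$-equivariant isomorphism $\theta:T_1\to T_2$.

*White vertices.* For a white vertex $u\in T_1$, the stabilizer $\Delta_u$ is rigid. By Lemma 7 it fixes a unique white vertex $\theta(u)\in T_2$. The map $\theta$ is equivariant, as is the map $\theta'$ defined in the opposite direction. Since $\Delta_u$ fixes $\theta'\theta(u)$, this vertex is $u$. By symmetry, $\theta$ is a bijection on white vertices.

*Black vertices.* Write $\Gamma_1=W_1\rtimes A_1$. For a black vertex $b\in T_1$ put $M_b=\Delta_b\cap W_1$. This group has finite index in a conjugate of some $W_L$. It acts freely on the white vertices of $T_1$, and hence on those of $T_2$. So it acts on both trees with trivial edge stabilizers.

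By Lemma 6, $M_b$ fixes a unique vertex $\theta(b)\in T_2$, necessarily black. Since $M_{\delta b}=\delta M_b\delta^{-1}$, the map $\theta$ is equivariant. Define $\theta'$ in the same way. Then $M_b$ fixes $\theta'\theta(b)$, so this vertex is $b$. By symmetry, $\theta$ is a bijection on black vertices.

*Edges.* In either tree, a white vertex $u$ and a black vertex $b$ are adjacent if and only if $\Delta_u\cap\Delta_b\ne1$. Indeed, edge stabilizers are infinite, while a longer path from $u$ to $b$ contains a second white vertex. So $\theta$ is an isomorphism of trees.

After conjugating the embedding of $\Delta$ in $\Gamma_2$, we may assume that $\theta$ sends the white vertex $1$ to the white vertex $1$. Now restrict to the stabilizer and the neighbours of this vertex. ∎

### 4.2. The boundary

The next proposition is needed only for parts 3–5 of Theorem C.

**Proposition 9.** *Let $(Y,R_1)$ and $(Y,R_2)$ be admissible. If $\tilde R_1$ is connected and $R_2$ is disconnected, then the groups $\pi_1B(Y,R_1)$ and $\pi_1B(Y,R_2)$ have non-homeomorphic boundaries.*

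*Proof.* Consider any admissible pair $(Y,R)$, with group $\Gamma$ and universal cover $X$. The subcomplex $Y$ is locally convex, so $A$ is quasiconvex. Quasiconvex subgroups with trivial intersection have disjoint limit sets [GMRS]. In particular, distinct translates of $\partial A$ are disjoint.

Call a closed subset of $\partial X$ *solid* if it is infinite and connected, and stays connected after removing any one or two points. We claim that the translates of $\partial A$ are exactly the maximal solid sets.

Being rigid, $A$ is one-ended, is not virtually a surface group, and does not split over a two-ended subgroup. By [Bo, Theorem 6.2] and [Sw], $\partial A$ is connected, locally connected and has no local cut points. So it is solid.

Conversely, let $C$ be solid. Each lift $\lambda$ of the core circle of an annulus is a hyperplane of $X$ and is a line. It bounds two convex half-spaces, whose limit sets cover $\partial X$ and meet in the two endpoints of $\lambda$. So $C$ lies in the limit set of exactly one of them, say $X_\lambda$.

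As $C$ is uncountable, it contains two points that are not endpoints of any $\lambda$. A geodesic $\gamma$ joining them has both ends eventually in the open half-space $X_\lambda\setminus\lambda$. By convexity it lies entirely in that open half-space, for every $\lambda$. A ray from a point of $\gamma$ to any point of $C$ stays in every $X_\lambda$, again by convexity.

Thus $C$ lies in the limit set of a single vertex space of the cyclic splitting. This limit set is a Cantor set or a translate of $\partial(A*F)$. The components of $\partial(A*F)$ are points and translates of $\partial A$. So $C$ lies in a translate of $\partial A$, and the claim follows.

It now suffices to show that $\partial X\setminus\partial A$ is connected for $R_1$ and disconnected for $R_2$.

Suppose $\tilde R$ is connected. The circles $w\,\partial\Sigma_e$, for $w\in W$ and $e$ an edge of $\tilde R$, miss $\partial A$ because $W\cap A=1$. For fixed $w$, the circles of adjacent edges meet. Also $ws\,\partial\Sigma_e=w\,\partial\Sigma_e$ for $s\in\Sigma_e$. As in Lemma 6, the union of all these circles is therefore connected. It is $\Gamma$-invariant, and hence dense. So $\partial X\setminus\partial A$ is connected.

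Suppose $R=R'\sqcup R''$ with both parts non-empty. Then $B(Y,R)=B(Y,R')\cup_YB(Y,R'')$, so $\Gamma$ splits over $A$, and $\tilde Y$ separates $X$ into two corresponding sides. A ray to a point outside $\partial A$ leaves every bounded neighbourhood of the convex set $\tilde Y$. The side it ends on is thus a locally constant function on $\partial X\setminus\partial A$. Both values occur, on circles $\partial\Sigma_e$ with $e$ lying over $R'$ and over $R''$. So $\partial X\setminus\partial A$ is disconnected. ∎

## 5. Proofs of Theorems B and C

Let $R\to Y$ be a connected graph, and let $N\le A$ be the image of $\pi_1R$. An epimorphism $\chi:N\to\mathbb Z/2$ defines a connected double cover $R^\chi\to R$. As $A$-sets,
$$\pi_0(\tilde R)=A/N,\qquad \pi_0(\widetilde{R^\chi})=A/\ker\chi .$$

**Lemma 10.** *Let $Y'\to Y$ be the cover given by a normal subgroup $A'$ with $A'\cap N\le\ker\chi$, for example $A'=1$. Put $R'=R\times_YY'$. Then $R^\chi$ pulls back to the trivial double cover of $R'$. Hence $B(Y',R'\sqcup R')$ covers both $B(Y,R^\chi)$ and $B(Y,R\sqcup R)$ with degree $[A:A']$.*

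*Proof.* Each component of $R'$ is the regular cover of $R$ corresponding to the preimage of $A'\cap N$ in $\pi_1R$. The character $\chi$ vanishes on this subgroup. ∎

### Proof of Theorem B

Let $E$ be a finitely presented infinite simple group containing an involution $z$, such as Thompson's group $T$. Apply Lemmas 4 and 5 to $Q=E\times\mathbb Z$ to obtain $Y$, $A$, $\pi$ and $K$.

The group $N=\pi^{-1}\langle z\rangle$ is finitely generated. Let $R\to Y$ be a subdivided rose whose fundamental group has image $N$. Let $\chi:N\to\mathbb Z/2$ be the epimorphism with kernel $K$.

*The complex and the lattice $H$.* Let $X$ be the universal cover of $B(Y,R\sqcup R)$. Exchanging the two copies of $R$ gives an involution of $B(Y,R\sqcup R)$ with quotient $B(Y,R)$. Let $H$ consist of all lifts to $X$ of this involution and of the identity. The $H$-orbits are the fibres of
$$\eta:X\to B(\tilde Y,\tilde R\sqcup\tilde R)\to B(\tilde Y,\tilde R)\to B(Y,R).$$
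Since $\eta$ is injective on open cells, $H$ acts without inversions.

*The other lattices.* For $n\geq1$ put $Q_n=E\times n\mathbb Z$ and $A_n=\pi^{-1}(Q_n)$. Let $Y_n\to Y$ be the corresponding cover. The pullback of $R$ to $Y_n$ consists of $n$ copies of $R$. Each carries the subgroup $N$, up to conjugacy in $A_n$, because the factor $\mathbb Z$ centralizes $z$.

For $0\le k\le n$, let $R_{n,k}$ be the double cover of this pullback that is $R^\chi$ over $k$ of the copies and trivial over the others. The pair $(Y_n,R_{n,k})$ is admissible, since every component carries a subgroup containing $K$. Put
$$\Gamma_{n,k}=\pi_1B(Y_n,R_{n,k}).$$

By Lemma 10, the pullback of $R_{n,k}$ to $\tilde Y$ is the trivial double cover of $\tilde R$. So $B(\tilde Y,\tilde R\sqcup\tilde R)$ covers $B(Y_n,R_{n,k})$, compatibly with the maps to $B(Y,R)$. Thus $\Gamma_{n,k}$ acts freely and cocompactly on $X$ and preserves every fibre of $\eta$. In particular $\Gamma_{n,k}\le G_H$.

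*Incommensurability.* The $A_n$-set $\pi_0(\tilde R_{n,k})$ consists of $k$ copies of $Q_n$ and $2(n-k)$ copies of $Q_n/\langle z\rangle$.

Let $A'\le A_n$ have finite index. Since $E$ has no proper finite-index subgroup, $\pi(A')=E\times nd\,\mathbb Z$ for some $d\geq 1$. Each of the copies above splits into $d$ orbits of $A'$.

On $Q_n$, every point stabilizer equals $K\cap A'$, which is normal in $A'$. On $Q_n/\langle z\rangle$, every point stabilizer maps onto a subgroup of order two in $E$, so it is not normal in $A'$. Hence $A'$ has
$$kd\ \text{ orbits with normal stabilizers},\qquad 2(n-k)d\ \text{ orbits with non-normal stabilizers}.$$
The ratio of these numbers determines $k/n$. By Proposition 8, $\Gamma_{n,k}$ and $\Gamma_{n',k'}$ can be commensurable only if $k/n=k'/n'$.

For $r=k/n$ in lowest terms put $\Gamma_r=\Gamma_{n,k}$. Then $\Gamma_0=\pi_1B(Y,R\sqcup R)$ has index two in $H$. The remaining assertions follow from Lemma 7. ∎

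### Proof of Theorem C

Let $P$ be given by a finite presentation with generators $y_1,\dots,y_m$, where $m\geq2$. Put
$$Q=P*F(t_1,\dots,t_m),\qquad z=[t_1,y_1]\cdots[t_m,y_m].$$
Lemma 4 gives $Y$, $A$, $\pi$ and the elements $b_j$. By Lemma 5, $A$ is rigid. We use the same letters for the generators of $Q$ and their lifts to $A$.

Let $R\to Y$ be the subdivided rose whose petals read $b_1,\dots,b_J$, $t_1,\dots,t_m$ and the word $z$. Let $N$ be the image of $\pi_1R$. Let $R^*\to R$ be the double cover in which only the last petal fails to lift to a loop. The images of $\pi_1R$ and $\pi_1R^*$ both contain
$$N_0=\langle b_1,\dots,b_J,t_1,\dots,t_m\rangle.$$
So the complexes
$$B_1=B(Y,R^*),\qquad B_2=B(Y,R\sqcup R)$$
come from admissible pairs. They are computable from the presentation of $P$. We make three observations.

**(a)** *If $P=1$, the boundaries of $\pi_1B_1$ and $\pi_1B_2$ are not homeomorphic.*

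In this case $N_0=A$, so $\widetilde{R^*}$ is connected. Apply Proposition 9.

**(b)** *If $P$ has a non-trivial quotient $\bar P$, then $B_1$ and $B_2$ have a common cover, which is finite if $\bar P$ is finite.*

Choose $j$ with $\bar y_j\neq1$. Write $\delta_g$, for $g\in\bar P$, for the standard basis of the base group of $(\mathbb Z/2)\wr\bar P$. Extend $P\to\bar P$ to a homomorphism
$$\psi:Q\to(\mathbb Z/2)\wr\bar P$$
by sending $t_j$ to $\delta_1$ and killing the other $t_i$. Then $\psi(z)=\delta_1+\delta_{\bar y_j}$.

So $\psi\pi$ maps $N$ into the base group. The coefficient of $\delta_{\bar y_j}$ is a homomorphism $\chi:N\to\mathbb Z/2$ that kills $N_0$ but not $z$. Thus $R^*=R^\chi$. Apply Lemma 10 with $A'=\ker(\psi\pi)$.

**(c)** *If $P$ has no non-trivial finite quotient, then $\pi_1B_1$ and $\pi_1B_2$ are not commensurable.*

Every finite quotient of $Q$ is generated by the images of the $t_i$. Since $K\le N_0$, the group $N_0$ maps onto every finite quotient of $A$. Hence $A'N_0=A$ for every finite-index subgroup $A'\le A$. So $A'$ has one orbit on $\pi_0(\widetilde{R^*})$ and two orbits on $\pi_0(\tilde R\sqcup\tilde R)$. Apply Proposition 8.

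By (b) and (c), each of properties 1 and 2 holds for $(B_1,B_2)$ exactly when $P$ has a non-trivial finite quotient. This is undecidable by the theorem of Bridson and Wilton [BW]. Replacing $P$ by $P*E$, with $E$ as in the previous proof, does not change its finite quotients and makes it non-trivial. By (b), we may therefore restrict to pairs with isomorphic universal covers.

By (a) and (b), each of properties 3, 4 and 5 holds exactly when $P\ne1$. This is undecidable by the Adian–Rabin theorem [Ra].

Finally, by Lemma 7 each $B_i$ has a finite special cover. Such a cover can be found by exhaustive search, since specialness is a finite combinatorial condition. Passing to these covers changes none of the five properties. ∎

## References

- [Ag] I. Agol, *The virtual Haken conjecture*, Doc. Math. 18 (2013).
- [Ba] H. Bass, *Covering theory for graphs of groups*, J. Pure Appl. Algebra 89 (1993).
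- [BF] M. Bestvina, M. Feighn, *A combination theorem for negatively curved groups*, J. Differential Geom. 35 (1992).
- [BK] H. Bass, R. Kulkarni, *Uniform tree lattices*, J. Amer. Math. Soc. 3 (1990).
- [BM] M. Burger, S. Mozes, *Lattices in product of trees*, Publ. Math. IHÉS 92 (2000).
- [Bo] B. Bowditch, *Cut points and canonical splittings of hyperbolic groups*, Acta Math. 180 (1998).
- [BS] M. Bridson, S. Shepherd, *Leighton's theorem: extensions, limitations and quasitrees*, Algebr. Geom. Topol. 22 (2022).
- [BW] M. Bridson, H. Wilton, *The triviality problem for profinite completions*, Invent. Math. 202 (2015).
- [DG] F. Dahmani, V. Guirardel, *The isomorphism problem for all hyperbolic groups*, Geom. Funct. Anal. 21 (2011).
- [GMRS] R. Gitik, M. Mitra, E. Rips, M. Sageev, *Widths of subgroups*, Trans. Amer. Math. Soc. 350 (1998).
- [Ha] F. Haglund, *Commensurability and separability of quasiconvex subgroups*, Algebr. Geom. Topol. 6 (2006).
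- [Hu] J. Huang, *Commensurability of groups quasi-isometric to RAAGs*, Invent. Math. 213 (2018).
- [HW] F. Haglund, D. Wise, *Special cube complexes*, Geom. Funct. Anal. 17 (2008).
- [Ja] A. Jategaonkar, *Integral group rings of polycyclic-by-finite groups*, J. Pure Appl. Algebra 4 (1974).
- [KM] O. Kharlampovich, A. Myasnikov, *Hyperbolic groups and free constructions*, Trans. Amer. Math. Soc. 350 (1998).
- [KS] B. Kitchens, K. Schmidt, *Automorphisms of compact groups*, Ergodic Theory Dynam. Systems 9 (1989).
- [LB] A. Le Boudec, *Rigidity and flexibility results for groups with a common cocompact envelope*, arXiv:2510.24581.
- [Le] F. T. Leighton, *Finite common coverings of graphs*, J. Combin. Theory Ser. B 33 (1982).
- [LT] S. Lim, A. Thomas, *Covering theory for complexes of groups*, arXiv:math/0605303.
- [MSSW] A. Margolis, S. Shepherd, E. Stark, D. Woodhouse, *Graphically discrete groups and rigidity*, arXiv:2303.04843.
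- [PW] P. Papasoglu, K. Whyte, *Quasi-isometries between groups with infinitely many ends*, Comment. Math. Helv. 77 (2002).
- [Ra] M. Rabin, *Recursive unsolvability of group theoretic problems*, Ann. of Math. 67 (1958).
- [Ri] E. Rips, *Subgroups of small cancellation groups*, Bull. London Math. Soc. 14 (1982).
- [Ro] J. Roseblade, *Applications of the Artin–Rees lemma to group rings*, Symposia Math. 17 (1976).
- [Sh] S. Shepherd, *Commensurability of lattices in right-angled buildings*, arXiv:2203.01210.
- [Sw] G. A. Swarup, *On the cut point conjecture*, Electron. Res. Announc. Amer. Math. Soc. 2 (1996).
- [Tr] V. Trofimov, *Graphs with polynomial growth*, Math. USSR Sb. 51 (1985).
- [Wi1] D. Wise, *Incoherent negatively curved groups*, Proc. Amer. Math. Soc. 126 (1998).
- [Wi2] D. Wise, *Complete square complexes*, Comment. Math. Helv. 82 (2007).
- [Wo1] D. Woodhouse, *Revisiting Leighton's theorem with the Haar measure*, Math. Proc. Cambridge Philos. Soc. 170 (2021).
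- [Wo2] D. Woodhouse, *Leighton's theorem and regular cube complexes*, arXiv:2109.03295.
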